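# Inapproximability in Multiple Interval Graphs and Box Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** MAXIMUM CLIQUE can be approximated within a factor $t$ in $t$-interval graphs when a representation is given. Francis, Gonçalves and Ochem asked whether some ratio depending only on $t$ can be achieved without one. We show that this is impossible unless P = NP. Already for 8-interval graphs, it is NP-hard to find a clique within any constant factor of the optimum, or a representation with any constant number of intervals per vertex. The proof turns any graph of bounded degree into an intersection graph of boxes in $\mathbb R^3$ with almost the same independence ratio. It follows that MAXIMUM INDEPENDENT SET for boxes in $\mathbb R^3$ has no constant-factor approximation, where only APX-hardness was known. For boxes in $\mathbb R^d$ we rule out the ratio $(\log N)^{\lfloor d/3\rfloor-\varepsilon}$, unless NP has randomized quasi-polynomial algorithms. The exponent is optimal for $d=3$, and optimal up to a constant factor for all $d\ge3$.

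## 1 Introduction

The *intersection graph* of a family of sets has one vertex for each set, and an edge for each pair of sets that meet. If every set is a union of $t$ intervals of the real line, the graph is a *$t$-interval graph* [27]. The least such $t$ is its *interval number*. If each set consists of one interval on each of $t$ disjoint lines, and all intervals have the same length, the graph is a *unit $t$-track graph*. A *box graph in $\mathbb R^d$* is an intersection graph of axis-parallel boxes in $\mathbb R^d$.

Butman et al. [4] approximated MAXIMUM CLIQUE in $t$-interval graphs within $(t^2-t+1)/2$. Kammer, Tholey and Voepel [17] lowered the ratio to $4t$, and Francis, Gonçalves and Ochem [13] lowered it to $t$. The problem is APX-hard for $t\ge 2$ [13]; see also [16]. These algorithms work on a representation, and deciding whether one exists is NP-complete for $t\ge2$ [28]. This led Francis et al. to the following questions.

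- Is there a function $c$ such that MAXIMUM CLIQUE can be $c(t)$-approximated in $t$-interval graphs given without a representation?
- Can one compute a $c(t)$-interval representation of a given $t$-interval graph?

The *size* of a maximum clique is easy to estimate, since the degeneracy of a $t$-interval graph lies between $\omega-1$ and $2t(\omega-1)$ [15]. The first question is therefore about finding a clique. We answer both questions in the negative.

**Theorem 1.** *For every $\delta>0$ it is NP-hard to distinguish the following cases for a graph on $N$ vertices:*

- *it is an 8-interval graph and a unit 18-track graph, and four cliques cover its vertices;*
- *its cliques have at most $\delta N$ vertices, and its interval number is at least $1/(4\delta)$.*

*Hence, unless P = NP, there is no constant $c$ for which a polynomial time algorithm finds, in every 8-interval graph, a clique of size $\omega/c$. The same holds for finding a $c$-interval representation.*

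Our hard instances are complements of box graphs, so they also bear on the problem of selecting as many disjoint boxes as possible among $N$ given ones. For rectangles, Mitchell [18] gave a constant-factor approximation. Divide and conquer, as in [1], loses a factor $O(\log N)$ for each further dimension, which gives the ratio $O(\log^{d-2}N)$ in $\mathbb R^d$. Chlebík and Chlebíková [7] proved APX-hardness for $d\ge3$. To our knowledge, a constant ratio has not been excluded in any fixed dimension. For the different problem of hitting boxes in $\mathbb R^3$ with prescribed points, it was recently excluded in [10].

**Theorem 2.** *MAXIMUM INDEPENDENT SET for boxes in $\mathbb R^3$ is NP-hard to approximate within any constant factor. It is also NP-hard to color a 4-colorable family of boxes in $\mathbb R^3$ with any constant number of colors.*

**Theorem 3.** *Let $d\ge3$ and $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\, n})$, no polynomial time algorithm approximates MAXIMUM INDEPENDENT SET for $N$ boxes in $\mathbb R^d$ within $(\log N)^{\lfloor d/3\rfloor-\varepsilon}$.*

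In both theorems the boxes are unweighted and are given by their coordinates. Theorem 1 and the coloring statement use the recent proof of the 2-to-1 Games Conjecture with perfect completeness [20]. The results on independent sets of boxes need only classical PCP theorems.

Box graphs in $\mathbb R^3$ with no triangle and large chromatic number go back to Burling [3], and Davies [8] obtained large girth. Tomon [25] proved nearly tight gaps between piercing and packing numbers of boxes. More recently [26], he constructed triangle-free box graphs with independence ratio $O(\log\log N/\log N)$ in $\mathbb R^3$, and $(\log N)^{-h+o(1)}$ in $\mathbb R^{6h-3}$. These bounds suggested the form of Theorem 3. A reduction needs more than such extremal examples: it must keep the large independent sets of an arbitrary input graph while creating no larger ones. In this respect our construction is a geometric relative of the sparse incomparability lemma [19].

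We borrow several ingredients. Our boxes touch a diagonal plane, as in [8] and in max point-tolerance graphs [5]. They are indexed by digit expansions, like the rectangles of Pach and Tardos [21], and are analyzed by first moment arguments in the spirit of [6, 25]. The *runs* of Section 4 are modelled on the incidence construction of Suk and Tomon [24]. The new step is to label the boxes by vertices of the input graph, each label being determined jointly by two digits on different axes.

Section 3 gives the geometric representations and Section 4 the construction. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6. We end with some open questions.

## 2 Preliminaries

We write $[m]=\{1,\dots,m\}$ and $s_+=\max(s,0)$. A graph $G$ has $|G|$ vertices, complement $\overline G$, independence number $\alpha(G)$ and *independence ratio* $\iota(G)=\alpha(G)/|G|$. Open and closed neighborhoods are denoted by $N(v)$ and $N[v]$.

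A *pointed representation* of $G$ assigns to each vertex $w$ two intervals $X(w)=[X^-(w),X^+(w)]$ and $J(w)=[J^-(w),J^+(w)]$, and a point $p(w)\in J(w)$. All five numbers lie in $\{0,\dots,K-1\}$ for some $K$. Distinct vertices $w,w'$ must be adjacent exactly when
$$X(w)\cap X(w')\ne\emptyset,\qquad p(w)\in J(w'),\qquad p(w')\in J(w).\tag{1}$$

We use Hoeffding's inequality in the following form. If $Y$ is a sum of $m$ independent variables, each confined to an interval of length $b$, then $\Pr[Y\ge \mathbb EY+s]\le\exp(-2s^2/(mb^2))$ for $s\ge0$.

## 3 Representations by boxes and by multiple intervals

**Theorem 4.** *Let $G$ be a graph with a pointed representation. Then*

- *$G$ is a box graph in $\mathbb R^3$, and the boxes can be computed from the representation;*
- *if $G$ is $\kappa$-colorable, with $\kappa\ge2$, then $\overline G$ is a $2\kappa$-interval graph;*
- *if $G$ is 4-colorable, then $\overline G$ is a unit 18-track graph.*

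The last two representations depend on a coloring of $G$. This is why they can exist and still be hard to find. We prove the three items in turn.

### 3.1 Boxes

Give $w$ the box
$$X(w)\times[p(w),J^+(w)]\times[J^-(w),p(w)].\tag{2}$$
The second factors of $w$ and $w'$ meet if and only if $p(w)\le J^+(w')$ and $p(w')\le J^+(w)$. The third factors meet if and only if $J^-(w')\le p(w)$ and $J^-(w)\le p(w')$. So the boxes meet exactly when (1) holds. Enlarging every box by $1/3$ in each direction gives nondegenerate boxes with the same intersections. ∎

### 3.2 Multiple intervals

Fix a proper $\kappa$-coloring. An Euler tour of the complete digraph on the colors gives a sequence $c_0,\dots,c_{\kappa(\kappa-1)}$ in which every ordered pair of distinct colors occurs consecutively. Each color occurs at most $\kappa$ times. For each position $s$, give every vertex $w$ of color $c_s$ the interval
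$$[\,3Ks+X^+(w)+1,\ \ 3K(s+1)+X^-(w)\,].$$
The intervals of position $s$ all contain the *core* $[3Ks+K,3Ks+3K]$, which meets no interval of another position. The interval of $w$ at position $s$ meets that of $w'$ at position $s+1$ if and only if $X^-(w)>X^+(w')$. Positions further apart do not meet. So far, two vertices of different colors meet exactly when $X(w)\cap X(w')=\emptyset$.

Now choose distinct numbers $\xi(w)\in(0,\frac12)$. For each color $c$, pick one position $s$ with $c_s=c$, put $o=3Ks+K+1$, and make two changes inside its core.

- For each $w$ of color $c$, delete the open interval $(o+J^-(w)-\frac12,\ o+J^+(w)+\frac12)$ from its interval.
- To each $w'$ of another color, give the one-point interval $o+p(w')+\xi(w')$.

The new points are distinct. The point of $w'$ lies in the set of $w$ if and only if $p(w')\notin J(w)$. Thus vertices of different colors now meet exactly when (1) fails. Vertices of the same color still share the left end of a core, and they are adjacent in $\overline G$. Each vertex has at most $\kappa+1+(\kappa-1)=2\kappa$ intervals. ∎

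### 3.3 Unit tracks

Condition (1) fails if and only if, for one of the two orderings $(w,w')$ of the pair,
$$X^-(w)>X^+(w'),\qquad J^-(w)>p(w'),\qquad\text{or}\qquad -J^+(w)>-p(w').$$
Fix an ordered pair $(c,c')$ of distinct colors and one of these inequalities, say $f(w)>g(w')$. Give each $w$ of color $c$ the interval $[f(w)-3K,f(w)]$, and each $w'$ of color $c'$ the interval $[g(w')+1,g(w')+1+3K]$. Intervals of the same color meet, and $w$ meets $w'$ if and only if $f(w)>g(w')$. A distant part of the same track handles an ordered pair formed by the other two colors. There are 12 ordered pairs and 3 inequalities, so 18 tracks suffice. ∎

## 4 The construction

Let $H$ be a graph on a set $V$ of $n$ vertices. Identify $V$ with a set of nonzero elements of a vector space $\Gamma$ over $\mathbb F_2$, where $|\Gamma|\le2n$. The parameters are positive integers $k,B,L$ and a table $\varphi:[B]^2\to\Gamma$.

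**Digits.** The set of *digits* is $\Sigma=[B]\times\Gamma\times[L]$. Put $M=|\Sigma|$ and identify $\Sigma$ with $\{0,\dots,M-1\}$ in lexicographic order. Two digits determine a *label*
$$\ell\big((b,\gamma,\tau),(b',\gamma',\tau')\big)=\varphi(b,b')+\gamma+\gamma'.$$
Each element of $\Gamma$ occurs $M/|\Gamma|$ times in every row and every column of $\ell$.

**Cells.** A *cell of level* $j\in[k]$ is a tuple of digits
$$w=(x_1,\dots,x_j;\ y_j,\dots,y_k).$$
Its label is $\ell(w)=\ell(x_j,y_j)$. Its *context* is $(j,z)$, where $z=(x_1,\dots,x_{j-1},y_j,\dots,y_k)$. There are $M/|\Gamma|$ cells with a given context and label, and
$$R=M^{k+1}/|\Gamma|$$
cells with a given level and label. Let $W$ be the set of cells whose label lies in $V$. Then $|W|=knR$.

A *run* is a set of $L$ cells of level $j$ that differ only in the last component $\tau$ of $y_j$. All cells of a run have the same label. We write $w\preceq c$ if $w$ and $c$ lie in the same run and $w$ has the smaller or equal value of $\tau$.

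**Probes.** A *probe* of $w$ is a choice of the missing digits $y_1,\dots,y_{j-1}$. It *passes through* the cells $(x_1,\dots,x_i;y_i,\dots,y_k)$ for $i<j$. A probe of $w\in W$ is *admissible* if all these cells have labels in $N_H(\ell(w))\cup\{0\}$.

To a cell $w$ with a probe we attach the following data, writing the integers below $K=M^k$ with $k$ digits in base $M$.

- $p(w)=\sum_{i=1}^k y_iM^{i-1}$.
- $X(w)$ is the interval of integers whose leading digits are $x_1,\dots,x_j$.
- $J(w)$ is the interval of integers whose leading digits are $y_k,\dots,y_{j+1},y$, where $y\ge y_j$ and $y$ differs from $y_j$ at most in its last component.

**Lemma 1.** *Let $w,w'\in W$ have levels $i\le j$, and give each an admissible probe.*

1. *If $i=j$, then (1) holds if and only if $w=w'$, whatever the two probes are.*
2. *If $i<j$, then (1) holds if and only if the probe of $w'$ passes through a cell $c\succeq w$. In that case $\ell(w)\ell(w')$ is an edge of $H$.*

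*Proof.* The intervals $X(w)$ and $X(w')$ meet exactly when the $x$-digits of $w$ are a prefix of those of $w'$. If $i=j$, the two other conditions say that $y_{j+1},\dots,y_k$ agree and that each of the two digits $y_j$ is at least the other. This proves the first statement.

If $i<j$, the prefix condition and $p(w')\in J(w)$ together say that the cell $c$ of level $i$ on the probe of $w'$ satisfies $c\succeq w$. They imply that $p(w)$ and $p(w')$ share the digits $y_j,\dots,y_k$, so $p(w)\in J(w')$ holds too. Finally, $\ell(w)=\ell(c)$ is nonzero, so it is a neighbor of $\ell(w')$. ∎

Let $P$ be a distribution on $\Gamma$. A *$P$-random probe* chooses, independently for each $i<j$, a label $u_i\sim P$ and then a uniform digit $y_i$ with $\ell(x_i,y_i)=u_i$. For $C\subseteq W$, let $F_C(w,P)$ be the probability that a $P$-random probe of $w$ *avoids* $C$, that is, passes through no cell of $C$. This number depends on $w$ only through its context.

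A *$P$-random chain* chooses, independently for each $i\in[k]$, a label $u_i\sim P$ and then a uniform pair $(x_i,y_i)$ with label $u_i$. It consists of the $k$ cells $c_j=(x_1,\dots,x_j;y_j,\dots,y_k)$.

**Lemma 2.** *A cell $w$ of level $j$ belongs to a $P$-random chain with probability $P(\ell(w))/R$. Given this event, $c_1,\dots,c_{j-1}$ are distributed as the cells on a $P$-random probe of $w$.*

*Proof.* The rows and columns of $\ell$ are balanced. So each $x_i$ is uniform, each $y_i$ is uniform, and given $x_i$ the digit $y_i$ is distributed as in a $P$-random probe. By independence of the pairs,
$$\Pr[c_j=w]=M^{-(j-1)}\cdot \frac{P(\ell(w))\,|\Gamma|}{M^{2}}\cdot M^{-(k-j)}=\frac{P(\ell(w))}R .$$
For $i<j$ the event $c_j=w$ fixes $x_i$ and does not involve $y_i$, which gives the second statement. ∎

## 5 NP-hardness in multiple interval graphs and box graphs

Theorems 1 and 2 follow from the next two statements, which are proved in the subsections below.

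**Theorem 5.** *Fix $\Delta$ and $k\ge2$. Given a graph $H$ of maximum degree at most $\Delta$, one can construct in polynomial time a graph $G$ with a pointed representation and a homomorphism to $H$, such that*
$$\iota(H)\le\iota(G)\le\iota(H)+3\Delta/\sqrt k .$$
*Moreover $|G|\ge4k$, and $G$ has at most $(k-1)|G|$ edges.*

**Theorem 6.** *For every $\delta>0$ there is a $\Delta$ such that, among graphs $H$ of maximum degree at most $\Delta$, it is NP-hard to distinguish 4-colorable graphs from graphs with $\iota(H)\le\delta$.*

*Proof of Theorem 1.* Take $H$ from Theorem 6 with parameter $\delta/2$, and apply Theorem 5 with $3\Delta/\sqrt k\le\delta/2$. Output $\overline G$, and let $N=|G|$. If $H$ is 4-colorable, so is $G$, and Theorem 4 gives the first case.

Otherwise $\omega(\overline G)\le\delta N$. Consider a $t$-interval representation of $\overline G$. For each edge, a left endpoint belonging to one of its vertices lies in the set of the other. Each of the at most $tN$ left endpoints lies in the sets of at most $\delta N$ vertices. So $\overline G$ has at most $t\delta N^2$ edges. It has at least $\binom N2-(k-1)N\ge N^2/4$ edges, and hence $t\ge1/(4\delta)$.

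Finally, take $\delta<1/(4c)$. Run an algorithm of either kind on $\overline G$, stop it at its time bound, and check its output. A clique of size at least $N/(4c)$, or a $c$-interval representation, is found in the first case and does not exist in the second. ∎

*Proof of Theorem 2.* For every constant $c$ there is a $\Delta$ such that the independence number of graphs of maximum degree $\Delta$ is NP-hard to estimate within a factor $2c$ [2]. Such graphs have $\iota(H)\ge1/(\Delta+1)$. For a large constant $k$, Theorem 5 therefore gives $\iota(H)\le\iota(G)\le2\iota(H)$, and Theorem 4 supplies the boxes. A $c$-approximation for $G$ would estimate $\alpha(H)$ within $2c$.

For coloring, the box graph $G$ in the preceding proof is either 4-colorable or has chromatic number at least $1/\delta$. ∎

### 5.1 Preserving the independence ratio

*Proof of Theorem 5.* Take $B=L=1$ and $\varphi=0$. Then $\Sigma=\Gamma$, $\ell(x,y)=x+y$ and $R=|\Gamma|^k$. Write $(j,z,u)$ for the unique cell with context $(j,z)$ and label $u$.

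We shall choose an admissible probe for each cell of $W$, and let $G$ be the graph on $W$ defined by (1). By Lemma 1, the neighbors of a vertex at lower levels are the cells of $W$ on its probe, and $\ell$ is a homomorphism to $H$. Its fibers have equal size. This gives every claim except the upper bound on $\iota(G)$.

If $v$ is isolated in $H$, each cell labeled $v$ has only one admissible probe. Otherwise let $P_v$ be uniform on $N_H(v)$, and let $U_v\subseteq\Gamma$ be the span of $N_H(v)$. A *window* is a pair $(v,Z)$, where $Z$ is a coset of $U_v^k$ in $\Gamma^k$. Note that $|Z|\le2^{\Delta k}$. The window *owns* the cells $(j,z,v)$ with $j\in[k]$ and $z\in Z$. No cell has two owners, so we can choose the probes window by window.

Fix a window and put $m=\lceil3\Delta\sqrt k\,|Z|\rceil$. A *candidate* is a set $C$ of $m$ cells $(j,z,u)$ with $z\in Z$, $u\in N_H(v)$ and distinct contexts. It is *bad* if, for every $(j,z,u)\in C$, the probe of $(j,z,v)$ avoids $C$. We claim that the probes can be chosen so that no candidate is bad.

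Give the owned cells independent $P_v$-random probes, and fix a candidate $C$. In a $P_v$-random chain we have $x_i+y_i\in U_v$ for all $i$. So the chain can meet $C$ only if $(x_1,\dots,x_k)\in Z$, which has probability $|Z|/R$. By Lemma 2, a cell $w\in C$ is the lowest cell of the chain in $C$ with probability $P_v(\ell(w))F_C(w,P_v)/R$. These events are disjoint, so
$$\sum_{w\in C}F_C(w,P_v)\le\Delta|Z|.$$
The cells $(j,z,u)$ and $(j,z,v)$ have the same context. By independence and the inequality of arithmetic and geometric means,
$$\Pr[C\text{ is bad}]=\prod_{w\in C}F_C(w,P_v)\le(\Delta|Z|/m)^m .$$
There are at most $\binom{k\Delta|Z|}{m}\le(ek\Delta|Z|/m)^m$ candidates. The expected number of bad ones is thus at most $(e/9)^m<1$, which proves the claim. A window has a bounded number of probe choices and of candidates, so exhaustive search finds suitable probes.

Now let $S$ be independent in $G$. Call $(j,z,v)\in S$ *crowded* if $S$ contains a *witness* $(j,z,u)$ with $u\in N_H(v)$. In each context, the labels of the uncrowded vertices of $S$ are independent in $H$. So there are at most $kR\,\alpha(H)=\iota(H)|G|$ uncrowded vertices.

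If a window owned $m$ crowded vertices, one witness for each would form a candidate. This candidate would be bad, since $S$ is independent. Hence each window owns at most $3\Delta\sqrt k\,|Z|$ crowded vertices. Their total number is at most $3\Delta\sqrt k\,nR=3\Delta|G|/\sqrt k$. ∎

### 5.2 Hard instances of bounded degree

Without the degree bound, Theorem 6 follows from [20] and the reduction of Dinur, Mossel and Regev [9]. We insert expanders into that reduction.

A *2-to-1 game* is a list $E$ of constraints. Each $e\in E$ has a left variable with values in $[2m]$, a right variable with values in $[m]$, and an exactly 2-to-1 map $\pi_e:[2m]\to[m]$. It is satisfied when $\pi_e$ sends the left value to the right value. We use two known results.

**Theorem 7 ([20, Theorem 1.1]).** *For every $\sigma>0$ there is an $m$ for which it is NP-hard to distinguish satisfiable 2-to-1 games from those in which no assignment satisfies more than a fraction $\sigma$ of the constraints.*

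**Lemma 3 ([9]).** *For every $\varepsilon>0$ there is an $s\ge1$ such that, for every $m$, each set $A\subseteq[4]^{2m}$ can be given a list $\mathcal L(A)\subseteq[2m]$ of size at most $s$ with the following property. Suppose that $A,A'$ have density at least $\varepsilon$, that $\pi,\pi':[2m]\to[m]$ are 2-to-1, and that $\pi(\mathcal L(A))\cap\pi'(\mathcal L(A'))=\emptyset$. Then some $x\in A$ and $x'\in A'$ satisfy $x_i\ne x'_{i'}$ whenever $\pi(i)=\pi'(i')$.*

The lists consist of the coordinates of large low-degree influence. The lemma is Theorem 3.1 together with Claim 2.7 of [9] (arXiv numbering), applied to the symmetric Markov operator on $[4]^2$ from that paper, which moves only between disjoint pairs.

*Proof of Theorem 6.* Put $\varepsilon=\delta/2$, take $s$ from Lemma 3, and let $\lambda=\varepsilon^2/(14s)$. Start from Theorem 7 with $\sigma<\varepsilon^2/(2s^2)$.

Partition $E$ according to the left variable. On each class place a regular expander, with loops and multiple edges allowed, whose nontrivial normalized eigenvalues have absolute value at most $\lambda$. Standard constructions do this with a degree that depends only on $\lambda$. Let $\mathsf A$ be the resulting random walk operator on $E$, and let $\mathsf A_0$ be the operator that averages over each class. Define $\mathsf B$ and $\mathsf B_0$ in the same way from the right variables. With the uniform measure on $E$, we have $\|\mathsf A-\mathsf A_0\|\le\lambda$ and $\|\mathsf B-\mathsf B_0\|\le\lambda$.

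The graph $H$ has vertex set $E\times[4]^{2m}$. Consider each walk $e,f,f',e'$ whose steps use $\mathsf A,\mathsf B,\mathsf A$ in this order. Join $(e,x)$ to $(e',x')$ if $x_i\neq x'_{i'}$ whenever $\pi_f(i)=\pi_{f'}(i')$. The degree is bounded by a constant.

If the game is satisfiable, color $(e,x)$ with $x_i$, where $i$ is the value of the left variable of $e$. This is a proper 4-coloring. In particular, if $H$ has a loop then the game is not satisfiable, and we output a complete graph on $\lceil1/\delta\rceil$ vertices instead.

Suppose that $H$ has no loop and has an independent set of density more than $\delta$. Let $A_e\subseteq[4]^{2m}$ be its slice at $e$. Call $e$ *good* if $A_e$ has density at least $\varepsilon$. The indicator $g$ of the good constraints has mean at least $\varepsilon$.

Let $h(e)\in\mathbb R^{2m}$ be the indicator vector of $\mathcal L(A_e)$ if $e$ is good, and $0$ otherwise. Let $\Pi$ be the operator that, at each $f\in E$, sums the entries of a vector over the fibers of $\pi_f$. Then $\|h\|^2\le s$ and $\|\Pi\|\le\sqrt2$. By Lemma 3, on a walk with both ends good, $\pi_f(\mathcal L(A_e))$ meets $\pi_{f'}(\mathcal L(A_{e'}))$. Hence
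$$\langle\Pi\mathsf Ah,\mathsf B\Pi\mathsf Ah\rangle\ge\langle \mathsf Ag,\mathsf B\mathsf Ag\rangle\ge\|\mathsf B_0\mathsf Ag\|^2-\lambda\ge\varepsilon^2-\lambda .$$
Replacing the three walk operators on the left by averages costs at most $2\lambda s$ each. Therefore
$$\langle\Pi\mathsf A_0h,\mathsf B_0\Pi\mathsf A_0h\rangle\ge\varepsilon^2-7\lambda s=\varepsilon^2/2 .$$

The vector $\mathsf A_0h(f)$ depends only on the left variable of $f$, and $\mathsf B_0\Pi\mathsf A_0h(f)$ only on its right variable. Both are nonnegative with sum at most $s$. Divide them by $s$, complete them to distributions, and draw values for all variables independently. The expected fraction of satisfied constraints is at least $\varepsilon^2/(2s^2)>\sigma$. ∎

## 6 Polylogarithmic hardness in box graphs

A *$q$-cover* of $H$ is a family of complete bipartite subgraphs that covers all edges and contains each vertex at most $q$ times. Each member has two nonempty *sides*. We write $\Lambda^*$ for the side opposite to $\Lambda$. Sides of different members are regarded as different.

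**Theorem 8.** *Fix $D\ge1$. Let $H$ be a graph on $n\ge2$ vertices, given with a $q$-cover, $q\ge1$, and let $k\ge4q^2\ln n$ be an integer. A randomized algorithm running in time $(nk)^{O(k)}$ constructs boxes in $\mathbb R^{3D}$ whose intersection graph $G$ always satisfies $\iota(G)\ge\iota(H)^D$, and with probability at least $2/3$ satisfies*
$$\iota(G)\le\Big(\frac{4q^2\ln n}{k}\Big)^D+4D\,\iota(H).$$

*Proof of Theorem 3.* Let $D=\lfloor d/3\rfloor$; unused dimensions are filled with a common interval. Let $h$ be a large multiple of $D$. Samorodnitsky and Trevisan [23] give a verifier for SAT with the following properties on formulas of size $s$.

- It has $\rho=s^{O(1)}$ random strings, and we may assume $\rho\ge4$.
- For each string it reads at most $h^2+2h$ proof bits, nonadaptively, and accepts at most $2^{2h}$ of their patterns.
- If the formula is satisfiable, some proof is accepted with probability at least $1/2$. Otherwise no proof is accepted with probability more than $2^{1-h^2}$.

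Let $r$ be the least integer with $k:=2^{h^2r/D}\ge(\log s)^h$. Repeat the verifier $r$ times and form the graph $H$ of Feige et al. [12]. A vertex is an $r$-tuple of random strings together with an accepted assignment to the bits read. Two vertices are adjacent if they disagree on a bit. Grouping the edges by that bit gives a $q$-cover with $q=r(h^2+2h)$.

We have $n\le2^{2hr}\rho^r$, and $\alpha(H)=(\rho\mu)^r$, where $\mu$ is the maximum acceptance probability. If $n<(\rho/2)^r$, the formula is therefore unsatisfiable. Otherwise
$$\iota(H)\ge2^{-3hr}\ \text{ if it is satisfiable},\qquad \iota(H)\le4^rk^{-D}\ \text{ if it is not}.$$

As $s$ grows, $q=k^{o(1)}$ and $\ln n\le k^{1/h+o(1)}$. Also $4^r\le k^{D/h}$. So Theorem 8 applies. It gives $\iota(G)\ge k^{-3D^2/h}$ in the first case, and $\iota(G)\le k^{-D+D/h+o(1)}$ with probability at least $2/3$ in the second.

Since $\log|G|\le k^{1+1/h+o(1)}$, the ratio of these bounds exceeds $(\log|G|)^{D-\varepsilon}$ when $h$, and then $s$, are large. As $k=O(\log^hs)$, the reduction takes quasi-polynomial time. ∎

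It remains to prove Theorem 8. Put $L=(Dn^2)^2$ and $\theta=1/(2q\ln n)$. Let $\nu_\Lambda$ be the uniform distribution on a side $\Lambda$. For each $v\in V$ and each side $\Lambda$, define distributions on $\Gamma$ by
$$P_v(u)=\frac1q\sum_{\Lambda\ni v}\nu_{\Lambda^*}(u),\qquad Q_\Lambda(u)=\theta\,\nu_\Lambda(u)\qquad(u\in V),$$
with the remaining mass on $0$. Let $\mathcal P$ be the family of these at most $(q+1)n$ distributions.

Cells labeled $v$ will receive $P_v$-random probes, which are admissible. The $Q_\Lambda$ occur only in the analysis. They are useful because Lemma 2 directly controls the $Q_\Lambda$-random probes of cells labeled in $\Lambda$. We first compare the two kinds of probes.

### 6.1 Choosing the labels

**Lemma 4.** *There is a $B=(nk)^{O(1)}$ such that, with probability at least $5/6$, a uniformly random table $\varphi$ has the following property. For every $C\subseteq W$,*
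$$\sum_{w\in W}\Big(F_C(w,P_{\ell(w)})-2\sum_{\Lambda\ni\ell(w)}F_C(w,Q_\Lambda)\Big)_+\le kR\,(\alpha(H)+2).\tag{3}$$

*Proof.* For $f\in\mathbb R^{\mathcal P}$ put
$$\Phi(f)=\sum_{v\in V}\Big(f(P_v)-2\sum_{\Lambda\ni v}f(Q_\Lambda)\Big)_+ .$$
This function is convex, and $3qn$-Lipschitz for the maximum norm. For $A\subseteq V$, define a linear map $T_A$ by $(T_Af)(P)=(1-P(A))f(P)$. Let $\mathcal K$ be the closed convex hull of all vectors $T_{A_1}\cdots T_{A_m}\mathbf 1$ with $m\ge0$.

These vectors are the avoidance probabilities that arise when membership in $C$ depends only on level and label. We bound $\Phi$ on $\mathcal K$, and then show that the avoidance probabilities of any $C$ are close to $\mathcal K$ on average. The second part uses duality, as in the dense model theorem [22].

*Step 1: $\Phi\le\alpha(H)+1$ on $\mathcal K$.* By convexity we may take $f=T_{A_1}\cdots T_{A_m}\mathbf1$. Call a side $\Lambda$ *light* if $f(Q_\Lambda)\ge1/2$, and *heavy* otherwise. Since $f(Q_\Lambda)\ge1-\theta\sum_i\nu_\Lambda(A_i)$, a heavy side has $\sum_i\nu_\Lambda(A_i)>q\ln n$. There are three kinds of vertices $v$.

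- If $v$ lies in a light side, its term in $\Phi(f)$ is $0$.
- If $v$ lies in a side whose opposite is heavy, its term is at most $f(P_v)\le\exp(-\sum_iP_v(A_i))\le1/n$.
- Otherwise every side containing $v$ is heavy and has a light opposite. These vertices form an independent set, because the ends of each edge lie in opposite sides. Each contributes at most $1$.

*Step 2: a property of the table.* For $f,g\in[-1,1]^{\mathcal P}$ and $u\in\Gamma\setminus V$, let $\psi(f,g,u)=\sum_{P\in\mathcal P}P(u)f(P)g(P)$. For $u\in V$, let $\psi(f,g,u)$ be the positive part of the same sum. Then
$$\sum_{u\in\Gamma}\psi(f,g,u)=\max_{A\subseteq V}\langle T_Af,g\rangle .\tag{4}$$
Put $\eta=1/(3qnk)$. We claim that, with probability at least $5/6$, all families $(f_y)_{y\in\Sigma}$ and $(g_x)_{x\in\Sigma}$ in $[-1,1]^{\mathcal P}$ satisfy
$$|\Gamma|\ \mathbb E_{x,y}\,\psi(f_y,g_x,\ell(x,y))\le\mathbb E_{x,y}\sum_{u\in\Gamma}\psi(f_y,g_x,u)+\eta,\tag{5}$$
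where $x$ and $y$ are independent uniform digits.

Let $b=|\Gamma||\mathcal P|$. For fixed families, the left side is an average of $B^2$ independent variables in $[-b,b]$, one for each entry of $\varphi$. Its mean is the first term on the right. It exceeds this mean by $\eta/2$ with probability at most $\exp(-B^2\eta^2/(8b^2))$.

Rounding all entries of the families toward zero to multiples of $\eta/(8b)$ changes each side by at most $\eta/4$. The number of rounded pairs of families is at most $(24b/\eta)^{2|\mathcal P|M}=(24b/\eta)^{2bLB}$. Its logarithm is linear in $B$, while the exponent in the failure probability is quadratic in $B$. Since $b$, $L$ and $1/\eta$ are $(nk)^{O(1)}$, a union bound proves the claim for some $B=(nk)^{O(1)}$.

*Step 3: induction on the level.* Assume (5) and fix $C$. Let $F_{j,z}\in[0,1]^{\mathcal P}$ be the vector of the numbers $F_C(w,P)$, where $w$ has context $(j,z)$. Let $\operatorname{dist}(f)$ be the distance from $f$ to $\mathcal K$ in the maximum norm. By convex duality,
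$$\operatorname{dist}(f)=\max_{\|g\|_1\le1}\big(\langle f,g\rangle-\mathcal K^*(g)\big),\qquad\text{where }\ \mathcal K^*(g)=\max_{f'\in\mathcal K}\langle f',g\rangle .$$
Each $T_A$ maps $\mathcal K$ into itself and does not increase distances. So, for $\|g\|_1\le1$, identity (4) gives
$$\sum_{u\in\Gamma}\psi(f,g,u)-\mathcal K^*(g)\le\max_A\operatorname{dist}(T_Af)\le\operatorname{dist}(f).\tag{6}$$

Fix $j<k$ and all entries of $z$ except the $j$th. Write $f_y$ for $F_{j,z}$ when $z_j=y$, and $f'_x$ for $F_{j+1,z}$ when $z_j=x$. Let $c(x,y)$ be $1$ if the cell $(z_1,\dots,z_{j-1},x;\,y,z_{j+1},\dots,z_k)$ lies in $C$, and $0$ otherwise. Conditioning on the digit $y_j$ of the probe gives
$$f'_x(P)=|\Gamma|\ \mathbb E_y\big[P(\ell(x,y))\,(1-c(x,y))\,f_y(P)\big].$$
Choose $g_x$ attaining the maximum in the formula for $\operatorname{dist}(f'_x)$. Since $c(x,y)=0$ whenever $\ell(x,y)\notin V$,
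$$\langle f'_x,g_x\rangle\le|\Gamma|\ \mathbb E_y\,\psi(f_y,g_x,\ell(x,y)).$$
Subtract $\mathcal K^*(g_x)$, average over $x$, and apply (5) and (6). We obtain
$$\mathbb E_x\operatorname{dist}(f'_x)\le\mathbb E_y\operatorname{dist}(f_y)+\eta .$$

As $F_{1,z}=\mathbf1\in\mathcal K$, it follows that $\mathbb E_z\operatorname{dist}(F_{j,z})\le k\eta$ for every $j$. Step 1 and the Lipschitz bound now give $\mathbb E_z\Phi(F_{j,z})\le\alpha(H)+2$. The left side of (3) equals $R\sum_j\mathbb E_z\Phi(F_{j,z})$. ∎

### 6.2 Choosing the probes

*Proof of Theorem 8.* Choose $\varphi$ at random as in Lemma 4. We build box graphs $G_s$ in $\mathbb R^{3s}$ for $s=0,\dots,D$, where $G_0$ is a single vertex, and output $G_D$.

Given $G'=G_{s-1}$, the vertices of $G_s$ are the pairs $(w,a)\in W\times V(G')$. Each pair receives its own independent $P_{\ell(w)}$-random probe of $w$. Its box is the product of the box (2), for this probe, with the box of $a$. By Lemma 1, the edges of $G_s$ are exactly the following:

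- $(w,a)(w,a')$, where $aa'$ is an edge of $G'$;
- $(w,a)(w',a')$, where $a\in N_{G'}[a']$ and the probe of $(w',a')$ passes through a cell $c\succeq w$.

In the second case $\ell(w)\ell(w')$ is an edge of $H$. So the pairs with $\ell(w)$ in an independent set of $H$, and $a$ in an independent set of $G'$, are independent in $G_s$. This gives $\iota(G_D)\ge\iota(H)^D$. Also $|G_D|=|W|^D=(nk)^{O(k)}$.

For the upper bound, we show that there are few maximal independent sets to consider, and that each is small in expectation.

*Step 1: $G_s$ has at most $(L+1)^{s|G_s|/L}$ maximal independent sets.* This holds for $s=0$. For $s\ge1$, a *pattern* assigns to each $w\in W$ a maximal independent set $I(w)$ of $G'$ and a set $C(w)\subseteq V(G')$, subject to $C(w)\subseteq C(c)$ whenever $w\preceq c$.

For each run and each $a\in V(G')$, there are $L+1$ ways to decide which of the sets $C(w)$ contain $a$. By induction, the number of patterns is at most $(L+1)^{s|G_s|/L}$. The set of patterns does not depend on the probes of $G_s$.

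Given a pattern, put
$$T(w)=I(w)\cap C(w),\qquad C_a=\{c\in W: C(c)\cap N_{G'}[a]\ne\emptyset\},$$
$$U=\{(w,a): a\in T(w)\text{ and the probe of }(w,a)\text{ avoids }C_a\}.$$
The set $U$ contains no edge of the first kind, since $I(w)$ is independent. For an edge of the second kind we would have $a\in C(w)\subseteq C(c)$, hence $c\in C_{a'}$, and so $(w',a')\notin U$. Thus $U$ is independent.

Conversely, let $S$ be independent in $G_s$, with slices $S(w)=\{a:(w,a)\in S\}$. Extend each $S(w)$ to a maximal independent set $I(w)$, and put $C(c)=\bigcup_{w\preceq c}S(w)$. If the probe of some $(w',a')\in S$ passed through a cell of $C_{a'}$, then $S$ would contain an edge of the second kind. So $S\subseteq U$. Every maximal independent set is therefore the set $U$ of some pattern.

*Step 2: the expected size of $U$.* Assume (3), and fix $G'$ and a pattern. Applying (3) to each set $C_a$ gives
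$$\mathbb E|U|=\sum_{w\in W}\sum_{a\in T(w)}F_{C_a}(w,P_{\ell(w)})\le|G'|\,kR\,(\alpha(H)+2)+2\sum_\Lambda Y_\Lambda,$$
where
$$Y_\Lambda=\sum_{w:\ \ell(w)\in\Lambda}\ \sum_{a\in T(w)}F_{C_a}(w,Q_\Lambda).$$

To bound $Y_\Lambda$, take a $Q_\Lambda$-random chain $c_1,\dots,c_k$. For each $j$ with $c_j\in W$, collect those $a\in T(c_j)$ for which none of $c_1,\dots,c_{j-1}$ lies in $C_a$. Vertices collected at the same step are nonadjacent. If $a$ is collected at step $i$, then $a\in C(c_i)$, so no vertex of $N_{G'}[a]$ is collected later. Thus no vertex is collected twice, and the collected vertices are independent in $G'$.

By Lemma 2, their expected number is $\theta Y_\Lambda/(|\Lambda|R)$. Hence $Y_\Lambda\le|\Lambda|R\,\alpha(G')/\theta$. Using $\sum_\Lambda|\Lambda|\le qn$ and $|G_s|=knR\,|G'|$, we get
$$\frac{\mathbb E|U|}{|G_s|}\le\frac{\alpha(H)+2}{n}+\frac{4q^2\ln n}{k}\,\iota(G').$$

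*Step 3: the union bound.* The number $|U|$ is a sum of $|G_s|$ independent indicators. It exceeds its mean by $|G_s|/n$ with probability at most $\exp(-2|G_s|/n^2)$. Since $\ln(L+1)\le\sqrt L$, there are at most $\exp(|G_s|/n^2)$ patterns. Also $|G_s|\ge L\ge2Dn^2$. So, except with probability $e^{-2D}$,
$$\iota(G_s)\le\frac{4q^2\ln n}{k}\,\iota(G_{s-1})+\frac{\alpha(H)+3}{n}.$$

The last term is at most $4\iota(H)$, and the coefficient of $\iota(G_{s-1})$ is at most $1$. Iterating from $\iota(G_0)=1$ gives the stated bound. The total failure probability is at most $1/6+De^{-2D}<1/3$. ∎

## 7 Concluding remarks

The table compares our lower bounds with earlier results. The first two rows assume P ≠ NP, and the last two use the assumption of Theorem 3.

| Problem | Earlier hardness | Ratio excluded here | Ratio achievable |
|---|---|---|---|
| Finding a clique in an 8-interval graph, no representation | APX-hard | every constant | 8, if a representation is given |
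| Interval number, promised to be at most 8 | NP-hard | every constant, for finding a representation | – |
| Disjoint boxes in $\mathbb R^3$ | APX-hard | $(\log N)^{1-\varepsilon}$ | $O(\log N)$ |
| Disjoint boxes in $\mathbb R^d$ | APX-hard | $(\log N)^{\lfloor d/3\rfloor-\varepsilon}$ | $O(\log^{d-2}N)$ |

The negative answers to the questions of [13] do not hinge on [20] alone. Section 5.2 can equally be run with the 4-to-1 games of Fei, Minzer and Wang [11] and the Markov operator of Guruswami and Sandeep [14]. It then gives eight colors in place of four, and Theorem 4 gives 16-interval graphs.

We do not know the smallest $t$ for which a representation is indispensable.

**Open question.** For $2\le t\le7$, can a clique within a constant factor of the optimum be found in a $t$-interval graph without a representation? For every fixed $t$, can a polylogarithmic ratio be achieved?

Each step of Section 6.2 spends three dimensions to gain one logarithm, whereas the algorithm loses one logarithm for each dimension.

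**Open question.** For $d\ge4$, is MAXIMUM INDEPENDENT SET for boxes in $\mathbb R^d$ hard to approximate within $(\log N)^{d-2-\varepsilon}$?
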